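\documentclass[12pt]{amsart}
\usepackage{amssymb,fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\SH}{\mathrm{SH}}
\newcommand{\DM}{\mathrm{DM}}
\newcommand{\Gr}{\mathrm{Gr}}
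\newcommand{\Spc}{\mathrm{Spc}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\Et}{\widetilde{E}}
\newcommand{\tw}[1]{\langle #1\rangle}
\newcommand{\iHom}{\underline{\mathrm{Hom}}}
\newcommand{\lra}{\longrightarrow}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\tors}{tors}
\DeclareMathOperator{\Diag}{Diag}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator*{\colim}{colim}

\begin{document}
\title{An algebraic model for rational equivariant motivic spectra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Given a reductive group $G$ over an algebraically closed field $k$ of characteristic zero, we determine the rational genuine $G$-equivariant stable motivic homotopy category of $k$. As a symmetric monoidal category it is the tensor product of Voevodsky's category of motives with the derived category of a graded abelian category of finite injective dimension. The second factor is built from torsion modules over a diagram of polynomial rings indexed by chains of subgroups.

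It follows that the rational equivariant motivic stable stems are free over the motivic cohomology of $k$. Over the complex numbers, Betti realization turns the same abelian category into a model for the rational equivariant spectra of the compact form of $G$.
\end{abstract}
\maketitle

\section{Introduction}
Given a reductive group $G$ over a field $k$, Hoyois \cite{Hoyois} has constructed a category $\SH^G(k)$ whose objects are the genuine cohomology theories on smooth $G$-varieties. We describe its rationalization when $k$ is algebraically closed of characteristic zero. The group may have any rank and need not be connected.

The answer has two factors, one depending on the field and one on the group. Write $\DM$ for Voevodsky's category of rational motives over $k$, and $\Gr$ for the derived category of graded $\Q$-vector spaces. We let $\Gr$ act on $\DM$ so that the shift of grading $\tw{1}$ becomes the Tate twist $(1)[2]$.

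\begin{thm}\label{thm:main}
For every reductive group $G$ over an algebraically closed field $k$ of characteristic zero there is a graded Grothendieck abelian category $\cA(G)$ of finite injective dimension, and an equivalence of symmetric monoidal $\infty$-categories
$$\SH^G(k)_\Q\;\simeq\; D(\cA(G))\otimes_{\Gr}\DM .$$
The symmetric monoidal category $D(\cA(G))$ is obtained by inverting spheres in a category of diagrams of torsion modules over ordinary graded polynomial rings.
\end{thm}

The rings are the Chow rings of the classifying stacks of the groups $\big(\bigcap_i N_G(H_i)/H_0\big)^\circ$, where $H_0\subseteq\dots\subseteq H_n$ runs through the chains of reductive subgroups whose centralizers all have the same rank. Precise statements are in Theorems \ref{thm:model} and \ref{thm:abelian}.

\subsection{Motivation}
Greenlees and Shipley developed the homotopy theory of modules over diagrams of rings \cite{GSdiag} in order to give an algebraic model for rational torus-equivariant spectra \cite{GStorus}. Behind this lies Greenlees's conjecture \cite{Gconj} that every compact Lie group has an abelian model, of injective dimension equal to its rank. The literature also contains models for free spectra \cite{GSfree}, for toral spectra \cite{BGK}, and for the subgroups of $SU(3)$ and $Sp(2)$ \cite{GSU3,GSp2}.

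Theorem \ref{thm:main} answers the corresponding question in algebraic geometry. For the trivial group it is Morel's identification of $\SH(k)_\Q$ with $\DM$; see \cite{CD}. The closest earlier equivariant results known to us are the tom Dieck splitting of Gepner and Heller for finite groups \cite{GH}, the work of Allen and Piessevaux on finite abelian groups \cite{AP}, and the study of Borel equivariant Tate motives by Soergel, Virk and Wendt \cite{SVW}.

The motivic statement specializes to a topological one for every compact Lie group (Corollary \ref{cor:betti}). It also asserts something that topology cannot see: the algebraic $K$-theory of $k$ plays no part in gluing the contributions of different subgroups. This is not automatic, since $K_1(k)$ already obstructs the formality of motivic cochains on classifying stacks (Remark \ref{rem:periods}). Our main observation is that the genuine category splits according to the rank of the centralizer of the isotropy group, and that within each piece semi-invariant functions on orbits remove the obstruction.

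Our $\cA(G)$ is not constructed in the same way as the standard model of \cite{GStorus}. We prove only that its injective dimension is less than $(\dim G+1)(\rk G+1)$, so we do not obtain the value predicted in \cite{Gconj}.

\subsection{Organization}
In Section \ref{sec:orbits} we reduce to homogeneous spaces, and in Section \ref{sec:split} we prove the splitting. In Section \ref{sec:diagram} we express each piece in terms of modules over a diagram of motivic rings. Section \ref{sec:formal} shows that this diagram is formal and deduces the algebraic model. The abelian category is constructed in Section \ref{sec:abelian}, and Section \ref{sec:apps} gives two applications. Appendix \ref{app:cell} records the form of the Cellularization Principle that we use.

Throughout, $k$ is as in Theorem \ref{thm:main}. Subgroups called $H$ or $K$ are closed and reductive, and $W_H=N_G(H)/H$. We work with $\infty$-categories \cite{HA}. A \emph{tensor category} is a presentably symmetric monoidal one, a \emph{tensor functor} is symmetric monoidal and preserves colimits, and $\cU[x^{-1}]$ is the universal tensor category under $\cU$ in which $x$ is invertible \cite{Robalo}.

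\section{Orbits and fixed points}\label{sec:orbits}
This section is preparatory. We establish rational motivic versions of Elmendorf's theorem \cite{Elm} and of the usual properties of geometric fixed points.

\subsection{Coefficients}
We identify $\SH(k)_\Q$ with $\DM$, and we use that $\SH(B)_\Q$ satisfies \'etale descent for smooth $k$-varieties $B$ \cite[14.3.4, 16.1.4, 16.2.14]{CD}. Put $\one\tw{n}=\one(n)[2n]$, and let $\cT\subseteq\DM$ be the localizing subcategory generated by these objects. Its objects are called \emph{Tate}.

The spectrum $\map(\one,\one\tw{n})$ is $\Q$ for $n=0$ and zero for $n<0$, and the symmetry of $\one\tw1\otimes\one\tw1$ is the identity. Hence there is a tensor functor $\iota:\Gr\to\cT$ with $\iota\Q\tw n=\one\tw n$. It identifies $\cT$ with the modules over a commutative algebra in $\Gr$ which vanishes in positive gradings and is $\Q$ in grading zero. Projection to grading zero gives a tensor functor
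$$\varepsilon:\cT\lra\Gr,\qquad \varepsilon\iota\simeq\mathrm{id}.$$

Both $\Gr$ and $\cT$ are generated by compact invertible objects. Over either of them, a colimit-preserving right adjoint of a linear functor is therefore linear, and so survives any extension of scalars. Moreover $-\otimes_\Gr\cT$ preserves limits of $\Gr$-modules, because $\cT$ is dualizable over $\Gr$.

We need some standard facts about reductive groups; compare \cite{Rich}.

\begin{lemma}\label{lem:standard}
(i) The groups $Z_G(H)$ and $N_G(H)$ are reductive, with Lie algebras $\fg^H$ and $\fg^H+\fh$.

(ii) The variety $(G/K)^H$ is a finite disjoint union of open $Z_G(H)^\circ$-orbits, and its motive is Tate.

(iii) The variety of maximal tori of a reductive group has motive $\one$.
\end{lemma}

\begin{proof}
Part (i) is classical. The orbits in (ii) are open because $\fg^H\to(\fg/\mathfrak k)^H$ is onto when $H\subseteq K$. Each is a quotient $C/C'$ of reductive groups. The motive of a reductive group is Tate by the Bruhat decomposition, and $M(C/C')=\colim M(C\times C'^{\,\bullet})$ by \'etale descent. For (iii), the motive of $C^\circ/T$ is that of the flag variety. It is a sum of objects $\one\tw i$, and the Weyl invariants of its rational Chow ring lie in degree zero.
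\end{proof}

\subsection{Generation by orbits}
Let $\Spc^G$ be the category of motivic $G$-spaces. It consists of the presheaves on smooth $G$-quasi-projective varieties which satisfy Nisnevich excision and invert torsors under $G$-vector bundles. The category $\SH^G(k)$ is obtained from pointed objects by inverting the spheres $S^V=V/(V\setminus 0)$ of all representations $V$. We use the following from \cite{Hoyois}.
\begin{enumerate}
\item Every such $G$-variety is the base of a vector bundle torsor with affine total space.
\item (Purity) If $Z\subseteq X$ is a smooth closed $G$-subvariety with normal bundle $\nu$, then $X/(X\setminus Z)\simeq\nu/(\nu\setminus Z)$ in $\Spc^G$.
\item Smooth $G$-varieties are compact in $\Spc^G$ and in $\SH^G(k)$, and the projective ones are dualizable in $\SH^G(k)$.
\item Restriction to a subgroup $K$ has a left adjoint $\ind_K^G=G\times_K-$, which satisfies the projection formula.
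\end{enumerate}

Let $\cN^G_{\DM}=\Spc^G\otimes_{\Spc}\DM$, and write $[X]$ for the object given by $X$; it is compact. The functors $Y\mapsto G/H\times Y$ and $X\mapsto X^H$ preserve smoothness, Nisnevich squares and vector bundle torsors. They form an adjunction which is linear over $\Spc$. We obtain a tensor functor $\Phi^H:\cN^G_\DM\to\DM$ with left adjoint $[G/H]\otimes-$.

\begin{prop}\label{prop:elm}
The objects $[G/H]\otimes m$, for $m\in\DM$, generate $\cN^G_\DM$. Equivalently, the functors $\Phi^H$ are jointly conservative.
\end{prop}

\begin{proof}
Let $\cF(X)$ be the family of reductive subgroups with a fixed point in $X$. Replacing $X$ by an affine variety as in (1) changes neither $[X]$ nor $\cF(X)$. For affine $X$, Luna's slice theorem \cite{Luna} says that $X$ is covered by saturated \'etale neighbourhoods of closed orbits $Gy$, each strongly \'etale over some $G\times_{G_y}V$ with $G_y$ reductive and $V$ linear. Finitely many neighbourhoods suffice, and every stabilizer is subconjugate to one of the $G_y$. Thus $\cF(X)$ has finitely many maximal conjugacy classes.

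Families of this kind satisfy the descending chain condition. Indeed, passing to a proper subfamily lowers the multiset of pairs $(\dim H,|\pi_0H|)$ attached to the maximal classes. We prove by induction on $\cF(X)$ that $[X]$ lies in the subcategory generated by the stated objects.

Take $X$ affine and nonempty, and $H$ maximal in $\cF(X)$. The set $Z=G\cdot X^H$ meets one of the neighbourhoods above only if $G_y$ is conjugate to $H$, and there it corresponds to $G\times_HV^H$. So $Z$ is closed and smooth, and it is an \'etale locally trivial bundle with fibre $G/H$ over the smooth affine variety $B=X^H/W_H$. The families of $X\setminus Z$ and $\nu\setminus Z$ are contained in $\cF(X)$ and omit $H$. By purity and induction it remains to treat $[Z]$.

The functor $B'\mapsto Z\times_BB'$ extends to a colimit-preserving functor $\SH(B)_\Q\to\cN^G_\DM$. Apply it to the \v Cech nerve of an \'etale cover trivializing $Z$. This expresses $[Z]$ as a colimit of objects $[G/H]\otimes M(B')$.
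\end{proof}

Let $\cN^G\subseteq\cN^G_\DM$ consist of the objects $X$ with every $\Phi^HX$ Tate. This tensor subcategory contains the spheres $S^V$. By Lemma \ref{lem:standard} it contains the objects $[G/H]\tw n$, which are compact generators. For any tensor category $\cE$ under $\cT$ put
$$\cS^G(\cE)=(\cN^G\otimes_\cT\cE)\big[(S^V)^{-1}\big].$$
Lemma \ref{lem:cell}, with cells $[G/H]\otimes m$, shows that $\cN^G\otimes_\cT\DM\simeq\cN^G_\DM$. Therefore
\begin{equation}\label{eq:SH}
\SH^G(k)_\Q\simeq\cS^G(\DM)\simeq\cS^G(\cT)\otimes_\cT\DM .
\end{equation}

\subsection{Geometric fixed points}
Since $S^{V^H}$ is invertible, $\Phi^H$ extends to a tensor functor $\cS^G(\cE)\to\cE$. Every representation of $K$ is a summand of a representation of $G$, so $\cS^K(\cE)=\cN^K\otimes_{\cN^G}\cS^G(\cE)$. Restriction, induction and the projection formula therefore extend as well.

Enumerate the nontrivial irreducible representations of $K$, and let $U_n$ be the sum of $n$ copies of each of the first $n$ of them (or of all of them, if there are fewer). Put $P^K_n=\ind_K^GS^{-U_n}$. We write $\iHom$ for mapping objects in $\cE$.

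\begin{prop}\label{prop:fixed}
The following hold in $\cS^G(\cE)$.

(i) The functors $\Phi^H$ are jointly conservative.

(ii) Applying $\Phi^K$ gives an equivalence $\colim_n\iHom(P_n^K,X)\simeq\Phi^KX$.

(iii) The objects $[G/H]$ are dualizable.
\end{prop}

\begin{proof}
For (ii) we may take $K=G$. Let $\Et=\colim S^{U_n}\in\cN^G$. If $H$ is proper then $G/H$ carries nonconstant functions, so $\dim U_n^H$ is unbounded and $\Phi^H\Et=0$. Since $\Phi^G\Et=\one$, the object $\Et$ is an idempotent algebra, and $\Phi^G$ is an equivalence from its modules to $\cT$. After extending scalars and inverting spheres, $\Phi^G$ identifies the $\Et$-modules in $\cS^G(\cE)$ with $\cE$.

Suppose that all $\Phi^HX$ vanish. Then $\Et\otimes X=0$. By induction on the group, $X$ restricts to zero on every proper subgroup $H$, so $[G/H]\otimes X=0$. The fibre of $\one\to\Et$ is built from twists of proper orbits, since its approximation by these cells is an equivalence on all fixed points. Hence $X=0$, proving (i).

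The inclusion $\cT\subseteq\DM$ has a colimit-preserving right adjoint $c$. Consequently $\cS^G(\cT)\to\cS^G(\DM)$ is fully faithful, with right adjoint $\mathrm{id}\otimes c$. By (i) its image consists of the objects with Tate fixed points. In particular the unit of $\cS^G(\cT)$ is compact. So $\iHom(\one,-)$ preserves colimits for $\cE=\cT$, and hence for every $\cE$. This gives
$$\colim_n\iHom(S^{-U_n},X)\simeq\iHom(\one,\Et\otimes X)\simeq\Phi^GX,$$
which is (ii).

The dual of a compact Tate motive is Tate, so it suffices to prove (iii) in $\SH^G(k)$. We show by induction on $\dim X$ that the Thom space of any $G$-vector bundle $\xi$ on a smooth $X$ is dualizable. If $X$ is projective, it is the cofibre of $\mathbb P(\xi)\to\mathbb P(\xi\oplus1)$. In general, embed $X$ in a smooth projective $G$-variety to which $\xi$ extends: take the closure of $X$ in the product of a projective space and a Grassmannian, and apply equivariant resolution of singularities \cite{Kollar}. Stratify the boundary by smooth $G$-subvarieties. By purity, removing a closed stratum changes the Thom space by a Thom space over that stratum, which has smaller dimension.
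\end{proof}

\section{Splitting by the rank of the centralizer}\label{sec:split}
Put $\rho(H)=\rk Z_G(H)$. This number can only go down as $H$ grows. In this section we show that subgroups with different values of $\rho$ do not interact once spheres are inverted.

Call a torus $S\subseteq G$ \emph{special} if it is the identity component of the centre of $L=Z_G(S)$. In that case $\rho(L)=\dim S$. There are finitely many conjugacy classes of special tori, since a reductive subgroup containing a maximal torus $T$ is determined by a set of roots and a subgroup of $N_G(T)/T$.

\begin{lemma}\label{lem:groups}
(i) A maximal torus $S$ of $Z_G(H)$ is special. With $L=Z_G(S)$, restriction
$$\{\lambda\in X^*(L):\lambda|_H=1\}\lra X^*(S/S\cap H)$$
is a rational isomorphism.

(ii) If $H_0\subseteq\dots\subseteq H_n$ and $\rho(H_0)=\rho(H_n)$, then $Z_G(H_n)^\circ$ maps onto the identity component of $\bigcap_iN_G(H_i)/H_0$.
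\end{lemma}

\begin{proof}
(i) The torus $Z(L)^\circ$ contains $S$ and centralizes $H\subseteq L$, so it equals $S$. The torus $Z(H)^\circ$ is central in $Z_G(H)$, so it lies in $S$; it follows that $Z(H)^\circ=(S\cap H)^\circ$. For any reductive group $C$, connected or not, restriction $X^*(C)\to X^*(Z(C)^\circ)$ is a rational isomorphism. Apply this to $L$ and to $H$.

(ii) Let $S$ be a maximal torus of $Z_G(H_n)$; it is also maximal in $Z_G(H_0)$. Modulo $\fh_0$, an element of the Lie algebra of $\bigcap N_G(H_i)$ lies in
$$(\fg^{H_n}+\fh_n)^{H_0}=\fg^{H_n}+\fh_n^{H_0}.$$
The subspace $\fh_n^{H_0}$ of $\fg^{H_0}$ is centralized by $S$. Hence it lies in $\mathrm{Lie}(S)\subseteq\fg^{H_n}$.
\end{proof}

For $0\le j\le\rk G$, let $\cN_j$ be the quotient of $\cN^G$ by the ideal of objects $X$ such that $\Phi^HX=0$ whenever $\rho(H)=j$. The objects $[G/H]\tw n$ with $\rho(H)=j$ have no maps to this ideal. They are therefore compact generators of $\cN_j$, and they still corepresent $\Phi^H$.

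\begin{prop}\label{prop:split}
The spheres $S^V$ are compact in each $\cN_j$, and
$$\cS^G(\cT)\simeq\prod_j\cN_j\big[(S^V)^{-1}\big].$$
\end{prop}

\begin{proof}
Let $Y_j=\coprod G/Z_G(S)$, where $S$ runs through the conjugacy classes of special tori of dimension at least $j$. A point $gZ_G(S)$ is fixed by $H$ exactly when $gSg^{-1}\subseteq Z_G(H)$. Thus $Y_j^H$ is nonempty exactly when $\rho(H)\ge j$. By Lemma \ref{lem:standard}, each of its components is a quotient of $Z_G(H)^\circ$ by the centralizer of a torus, and so has the motive of a partial flag variety.

Let $E_j\in\cN^G$ be the realization of the \v Cech nerve of $Y_j$, and let $\Et_j$ be the cofibre of $E_j\to\one$. Then $\Phi^HE_j$ is $\one$ for $\rho(H)\ge j$ and zero otherwise. The ideal defining $\cN_j$ is thus the annihilator of $E_j/E_{j+1}$, and it is generated by $E_{j+1}$ and $\Et_j$.

In $\cS^G(\cT)$ the object $[Y_j]$ is dualizable, so it has an Euler characteristic $\chi_j:\one\to\one$. The number $\Phi^H\chi_j$ is a positive integer for $\rho(H)\ge j$ and zero otherwise. By Proposition \ref{prop:fixed}(i), the composite $E_j\to\one\to\one[\chi_j^{-1}]$ is an equivalence. So the $E_j$ are the images of a decreasing sequence of idempotents of $\one$. These split $\cS^G(\cT)$ into factors, of which the $j$th is the quotient by $E_{j+1}$ and $\Et_j$. Quotients commute with inversion, and the product decomposition follows.

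Now let $S$ run through the classes of special tori of dimension exactly $j$, and write $L=Z_G(S)$. Form the sum of the coinvariants of the objects $[G/L]$ under the finite groups $N_G(S)/L$. For $\rho(H)=j$, the functor $\Phi^H$ takes this sum to the motive of the variety of maximal tori of $Z_G(H)$, which is $\one$. Hence the unit of $\cN_j$ is a retract of $\bigoplus[G/L]$, and $S^V$ is a retract of $\bigoplus\ind_L^GS^V$.

Since $S^V$ is compact in $\cN^L$, the last object lies in the thick subcategory generated by twists of orbits $[G/H]$ with $H\subseteq L$. These have $\rho(H)\ge j$, and those with $\rho(H)>j$ vanish in $\cN_j$.
\end{proof}

\begin{remark}
Splitting by Euler characteristics is the method of tom Dieck's Burnside ring \cite{tD}. For connected $G$, the factor with $j=\rk G$ is the counterpart of the toral part in \cite{BGK}. The decomposition is coarser than the blocks of \cite{GSp2}.
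\end{remark}

\section{The diagram of rings}\label{sec:diagram}
Fix $j$. In this section we describe $\cN_j$ as a category of diagrams in which the ambient category varies from place to place, as in \cite{GSdiag}. We begin with the categories that occur.

\subsection{A single classifying stack}
Let $\cX$ be the $\infty$-topos of \'etale sheaves on smooth $k$-varieties. By descent, the motive extends to a tensor functor $M:\cX\to\DM$. For $B\in\cX$ put
$$\DM[B]=\cX_{/B}\otimes_\cX\DM,\qquad A(B)=c\,\iHom_\DM(M(B),\one).$$
Here $A(B)$ is a commutative algebra in $\cT$ whose homotopy is the motivic cohomology of $B$. Both constructions take colimits to limits. The pullback $f^*$ along any map has a linear left adjoint $f_\sharp$ satisfying base change.

If $B$ is a disjoint union of classifying stacks of reductive groups, let $\cT[B]\subseteq\DM[B]$ consist of the objects with Tate fibres, and put $\Gr[B]=\cT[B]\otimes_{\cT,\varepsilon}\Gr$. Write $e$ for the base point of $BC$ and $p$ for the map to the point. Then $e^*$ is conservative and detects invertibility, and the twists of $e_\sharp\one$ are compact generators of $\cT[BC]$. In particular the functors $f_\sharp$ respect these subcategories.

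We regard a graded polynomial ring $R$ as an algebra in $\Gr$, with its part of degree $i$ in grading $-i$. Let
$$\tors(R)=\Mod_R(\Gr)\big/\{X:\Q\otimes_RX=0\}.$$
This tensor category is functorial in $R$. It is the cellularization at the twists of $\Q$, and it is equivalent to the category of complexes with torsion homology \cite{DG}.

\begin{lemma}\label{lem:borel}
Let $C$ be connected and reductive, with Chow ring $R=CH^*(BC)_\Q$. Then $A(BC)\simeq\iota R$. For any such equivalence, the canonical functor $F:\Mod_{A(BC)}(\cT)\to\cT[BC]$ induces an equivalence $\tors(R)\otimes_\Gr\cT\simeq\cT[BC]$.
\end{lemma}

\begin{proof}
Let $T$ be a maximal torus of $C$, and write $q:BT\to BC$. By Lemma \ref{lem:standard}(iii), $M(BN_C(T))\simeq M(BC)$. So the motivic cohomology of $BC$ consists of the Weyl invariants in that of $BT$. It is therefore $R\otimes H^{**}(k)$, with $R=\Q[c_1,\dots,c_m]$ and $m=\rk C$. Choosing representatives of the $c_i$ gives $\iota R\simeq A(BC)$.

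A map $X\to\one\tw i$ in $\cT[B]$ is a motivic cohomology class of $p_\sharp X$, and equivalences can be checked on fibres. Thus the Thom class of a line bundle identifies its Thom object with $\one\tw1$. For $BT$, it follows that $e_\sharp\one$ is a tensor product of fibres of maps $\one\to\one\tw1$. Likewise, classes on $BT$ which restrict to a basis of $CH^*(C/T)_\Q$ identify $q_\sharp\one$ with a finite sum of twists of $\one$. Hence, for $BC$, the object $e_\sharp\one$ lies in the thick subcategory generated by the twists of $\one$.

The functor $F$ is fully faithful on compact objects, so $e_\sharp\one=F\kappa$ with $\kappa$ compact. The map $\map(\kappa,X)\to\map(F\kappa,FX)$ is an equivalence for compact $X$. Both sides preserve colimits, so it is one for all $X$. By Lemma \ref{lem:cell}, $\cT[BC]$ is the quotient by $\ker F$. Finally, $e^*FX$ is the Koszul complex of $X$ on $c_1,\dots,c_m$. So $\ker F$ is the ideal generated by the modules $\iota R[1/c_i]$, and the modules $R[1/c_i]$ generate the ideal defining $\tors(R)$.
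\end{proof}

This lemma is a motivic form of the main theorem of \cite{GSfree}; see also \cite{SVW}.

\subsection{Chains of orbits}
Let $B_n$ be the stack whose points over $U$ are the chains of $G$-maps $O_0\to\dots\to O_n$ over $U$, where each $O_i$ is \'etale locally $U\times G/H_i$ with $\rho(H_i)=j$. The simplicial stack $B_\bullet$ is the nerve of a category internal to $\cX$. By Lemma \ref{lem:standard}(ii), every family of chains is \'etale locally constant. Hence
$$B_n=\coprod BC(H_\bullet),\qquad C(H_\bullet)=\bigcap_iN_G(H_i)/H_0,$$
where $H_0\subseteq\dots\subseteq H_n$ runs through conjugacy classes of chains. The groups $C(H_\bullet)$ are reductive by Lemma \ref{lem:groups}(ii).

For a cosimplicial tensor category $\cM^\bullet$, define the category of \emph{diagrams} to be the end
$$\Diag(\cM^\bullet)=\int_{[n]\in\Delta}\mathrm{Fun}([n]^{\op},\cM^n).$$
An object consists of $X\in\cM^0$, a map between its two images in $\cM^1$, and coherent transitivity data. The tensor product is objectwise.

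\begin{prop}\label{prop:diag}
There is an equivalence $\cN_j\simeq\Diag(\cT[B_\bullet])$ of tensor categories under $\cT$, taking $\Phi^H$ to evaluation at the point $G/H$ of $B_0$.
\end{prop}

\begin{proof}
The category $\Diag(\cX_{/B_\bullet})$ is the category of internal presheaves on $B_\bullet$. A smooth $G$-variety $X$ defines the presheaf $O\mapsto\mathrm{Hom}_G(O,X)$, whose value at $G/H$ is $X^H$. Pass to motives. Equivalences in $\Diag(\DM[B_\bullet])$ are detected by the evaluations, so we obtain a tensor functor $F:\cN^G_\DM\to\Diag(\DM[B_\bullet])$ under $\DM$, with $(FX)(G/H)=\Phi^HX$.

For $m\in\DM$, the functors $-\otimes m:\cX_{/B}\to\DM[B]$ commute with $f^*$ and $f_\sharp$. Their right adjoints therefore commute with $f^*$, and the adjunction passes to diagrams. The presheaf defined by $G/H$ is representable when $\rho(H)=j$. The internal Yoneda lemma \cite{Martini} identifies maps out of it with sections over the point $G/H$. It follows that
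$$\map\big(F([G/H]\otimes m),Y\big)\simeq\map\big(m,Y(G/H)\big).$$
Restrict $F$ to objects with Tate values, and apply Lemma \ref{lem:cell} to the cells $[G/H]\tw n$ with $\rho(H)=j$.
\end{proof}

Let $\pi B_n=\coprod B\pi_0C(H_\bullet)$. The map $B_n\to\pi B_n$ is the universal map to a constant groupoid, so it is simplicial. Let $J\to\Delta^{\op}$ be the Grothendieck construction of $\pi B_\bullet$. For $x\in\pi B_n$ let $F_x$ be the fibre of $B_n$ over $x$; it is the classifying stack of a group $C(H_\bullet)^\circ$. This defines a functor $F_{(-)}:J\to\cX$, and naturally in $[n]$ we have
\begin{equation}\label{eq:limit}
\cT[B_n]\simeq\lim_{x\in\pi B_n}\cT[F_x].
\end{equation}

Our diagram of rings is the $J^{\op}$-diagram of ordinary graded polynomial rings $R(x)=CH^*(F_x)_\Q$. The associated algebraic category is
$$\cC_j=\Diag\Big([n]\mapsto\lim_{x\in\pi B_n}\tors(R(x))\Big).$$

\section{Formality}\label{sec:formal}
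To compare $\cN_j$ with $\cC_j$ we must make the equivalences of Lemma \ref{lem:borel} coherent.

\begin{remark}\label{rem:periods}
This cannot be done for all classifying stacks at once. An element $t\in k^\times$ is an automorphism of the identity map of $B\Gm$, and it acts on the tautological line bundle by $t$. It therefore moves the first Chern class round the loop $t\in H^{1,1}(k)=k^\times\otimes\Q$, which is nonzero unless $t$ is a root of unity. A diagram of the form $\iota R$ has no such loops.
\end{remark}

\subsection{Semi-invariant functions}
The diagram attached to a fixed value of $\rho$ is better behaved.

\begin{thm}\label{thm:formal}
The functors $x\mapsto A(F_x)$ and $x\mapsto\iota R(x)$ are equivalent as $J^{\op}$-diagrams of commutative algebras in $\cT$. Consequently $\cN_j\simeq\cC_j\otimes_\Gr\cT$ as tensor categories under $\cT$.
\end{thm}

\begin{proof}
We first pass to a cover whose automorphism groups have tori as identity components. For a special torus $S$ of dimension $j$, put $L=Z_G(S)$ and $N=N_G(S)$. Consider the stack of chains of $N$-orbits which are locally of the form $N/H$, with $H\subseteq L$ and $\rho(H)=j$. Let $\hat B_n$ be the disjoint union of these stacks over the conjugacy classes of $S$. Induction to $G$ gives a simplicial map $\hat B_\bullet\to B_\bullet$.

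A lift of the chain $G/H_0\to\dots\to G/H_n$ is a $G$-map $G/H_n\to G/N$ such that $H_n$ centralizes the corresponding conjugate of $S$. By Lemma \ref{lem:groups}(i), the fibre of $\hat B_n\to B_n$ is thus the variety of maximal tori of $Z_G(H_n)$. By Lemma \ref{lem:groups}(ii), the part of $\hat B_n$ over $BC(H_\bullet)$ is the classifying stack of a group with identity component $S/S\cap H_0$, for a suitable conjugate $S$.

Define $\pi\hat B_n$, $\hat J$ and $\hat F_y$ as before, so that $\hat F_y\simeq B(S/S\cap H_0)$. The functor $\hat J\to J$ is a left fibration whose fibres are classifying spaces of finite groups. The map
$$\colim_{y\mapsto x}\hat F_y=F_x\times_{B_n}\hat B_n\lra F_x$$
induces an equivalence of motives, by Lemma \ref{lem:standard}(iii). Hence, naturally in $x$,
\begin{equation}\label{eq:weyl}
A(F_x)\simeq\lim_{y\mapsto x}A(\hat F_y).
\end{equation}

Next we construct line bundles on $\hat B_\bullet$. Let $O$ be one of the $N$-orbits above. Its $L$-orbits form a finite set $O/L$, on which $N/L$ acts freely and transitively. Let $\Lambda(O)$ be the group of $N$-maps $\lambda:O/L\to X^*(L)$ such that each $\lambda(o)$ is trivial on the stabilizers of the points of $o$. For such a $\lambda$ put
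$$\ell(O,\lambda)=\bigotimes_{o\in O/L}\big\{f\in\mathcal O(o)\;:\;f(lz)=\lambda(o)(l)\,f(z)\text{ for }l\in L,\ z\in o\big\}.$$
Each factor is a line. Multiplication of functions makes $\ell(O,-)$ a symmetric monoidal functor from the discrete group $\Lambda(O)$ to lines. A map $O\to O'$ gives a bijection $O/L\to O'/L$ and an inclusion $\Lambda(O')\subseteq\Lambda(O)$. Pullback of functions gives isomorphisms $\ell(O',\lambda)\to\ell(O,\lambda)$, compatible with products and with composition.

No choices were made, so all this applies to families. Apply it to the first term $O_0$ of a chain; for a simplicial operator $\alpha:[m]\to[n]$, use the map $O_0\to O_{\alpha(0)}$. The sheaf $\Lambda(O_0)$ is locally constant, and so comes from $\pi\hat B_n$. We obtain a functor $\Lambda$ from $\hat J^{\op}$ to abelian groups, and a map of $\hat J^{\op}$-diagrams of Picard groupoids
$$\ell:\Lambda(y)\lra\Pic(\hat F_y).$$

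The equivalence $\Q(1)[1]\simeq\Gm\otimes\Q$ makes the first Chern class a natural map of spectra $\Pic(B)\to\map(\one\tw{-1},A(B))$. Composing with $\ell$ and taking free commutative algebras gives a map of diagrams
\begin{equation}\label{eq:sym}
\iota\Sym\big(\Lambda(y)_\Q\tw{-1}\big)\lra A(\hat F_y).
\end{equation}
The group $\Lambda(N/H_0)$ consists of the characters $\lambda$ of $L$ which are trivial on $H_0$. An element $s\in S$, acting on $N/H_0$ by right translation, multiplies each factor of $\ell(N/H_0,\lambda)$ by $\lambda(s)$. So $\ell$ induces $|N/L|$ times the restriction map of Lemma \ref{lem:groups}(i), up to sign. It is therefore a rational isomorphism onto the character group of the torus $S/S\cap H_0$, and \eqref{eq:sym} is an equivalence.

Finally, take the limits in \eqref{eq:weyl}. They are invariants of finite groups, so rationally they commute with $\iota$ and preserve ordinary graded rings. Thus $A(F_{(-)})$ is $\iota$ applied to a diagram of ordinary graded rings. Taking Chow groups identifies that diagram with $R$. The last assertion follows from Lemma \ref{lem:borel}, \eqref{eq:limit} and Proposition \ref{prop:diag}, because $-\otimes_\Gr\cT$ commutes with limits and with functor categories.
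\end{proof}

\subsection{Inverting spheres}
Let $\cC=\prod_j\cC_j$. Evaluation defines tensor functors $\Phi^H:\cC\to\Gr$. Call an object of $\cC$ a \emph{sphere} if it is compact and all its values under the $\Phi^H$ are invertible. We define the algebraic model to be
$$\cD(G)=\cC\big[\,\text{spheres}^{-1}\big].$$
We have not shown that $S^V$ comes from an object of $\cC$, and the next proof avoids the question.

\begin{thm}\label{thm:model}
There are equivalences of tensor categories
$$\cD(G)\simeq\cS^G(\Gr)\qquad\text{and}\qquad\SH^G(k)_\Q\simeq\cD(G)\otimes_\Gr\DM ,$$
where $\Gr$ lies under $\cT$ by way of $\varepsilon$.
\end{thm}

\begin{proof}
Let $\cT'$ denote $\cT$, regarded as a category under $\cT$ by way of $\iota\varepsilon$. Let $\cE$ be one of $\Gr$, $\cT$ and $\cT'$, and define spheres in $\cC\otimes_\Gr\cE$ as above. By Proposition \ref{prop:split} and Theorem \ref{thm:formal}, $\cS^G(\cE)$ is obtained from $\cC\otimes_\Gr\cE$ by inverting certain spheres, namely the images of the $S^V$.

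We claim that every sphere then becomes invertible. The compact objects of $\cC\otimes_\Gr\cE$ are generated as a thick subcategory by twists of summands of orbits. By Proposition \ref{prop:fixed}(iii) they become dualizable. If $X$ is a sphere, the evaluation $X^\vee\otimes X\to\one$ is an equivalence by Proposition \ref{prop:fixed}(i). Hence
$$\cS^G(\cE)\simeq(\cC\otimes_\Gr\cE)\big[\,\text{spheres}^{-1}\big].$$
For $\cE=\Gr$ this is the first assertion. The right-hand side depends on $\cE$ only as a category under $\Gr$, and $\cT$ and $\cT'$ agree under $\Gr$ because $\iota\varepsilon\iota\simeq\iota$. Therefore
$$\cS^G(\cT)\simeq\cS^G(\cT')\simeq\cD(G)\otimes_\Gr\cT,$$
compatibly with the action of the last factor. Now use \eqref{eq:SH}.
\end{proof}

\section{The abelian model}\label{sec:abelian}
In this section we show that $\cD=\cD(G)\simeq\cS^G(\Gr)$ is a derived category, which completes the proof of Theorem \ref{thm:main}.

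Remembering the action of $W_H$ on $X^H$ refines $\Phi^H$ to a tensor functor $\varphi^H:\cD\to\Gr[BW_H]$. For a reductive group $C$ and $X\in\Gr[BC]$, let $\bar pX\in\Gr$ be the result of restricting to $BC^\circ$ and applying $p_\sharp$. Define
$$h=(h_H):\cD\lra\prod_{(H)}\Gr,\qquad h_H=\bar p\,\varphi^H .$$
Thus $h_H$ is the Borel homology of the geometric fixed points. Let $I$ be the right adjoint of $h$, and put $b=(\dim G+1)(\rk G+1)$.

\begin{thm}\label{thm:abelian}
The objects $X$ of $\cD$ for which $hX$ lies in homological degree zero form a Grothendieck abelian category $\cA(G)$ of injective dimension less than $b$, and $\cD\simeq D(\cA(G))$. The category $\cA(G)$ consists of the coalgebras over the exact comonad $hI$ on families of graded vector spaces.
\end{thm}

The proof uses three lemmas. Below, ``degree'' always means homological degree.

\begin{lemma}\label{lem:orbits}
Let $C$ be reductive.

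(i) If $e^*X$ has homology in a given interval of degrees, so do $\bar pX$ and $p_\sharp X$.

(ii) A composite of $\rk C+1$ maps in $\Gr[BC]$, each killed by $\bar p$, is zero. In particular $\bar p$ is conservative.
\end{lemma}

\begin{proof}
Rationally, $X$ is a natural retract of the object induced from its restriction to $C^\circ$. So we may assume that $C$ is connected, and then $\Gr[BC]=\tors(R)$ by Lemma \ref{lem:borel}. Since $p_\sharp$ is linear and preserves colimits, it is given by tensoring over $R$ with $p_\sharp\one$. The graded dual of this module is $R$, so $p_\sharp\one$ is the graded dual $R^\vee$. As $R^\vee$ is a union of modules of finite length, $X\otimes_RR^\vee$ is a filtered colimit of finite extensions of twists of $X\otimes_R\Q=e^*X$. This proves (i).

Up to shift and twist, $R^\vee$ is the local cohomology of $R$. Hence $-\otimes_RR^\vee$ embeds $\tors(R)$ fully faithfully in $\Mod_R(\Gr)$ \cite{DG}. The ring $R$ has global dimension $\rk C$, so a composite of $\rk C+1$ maps which vanish on homology is zero \cite{Chr}.
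\end{proof}

For a smooth $K$-variety $Y$, there is an equivalence of stacks
$$\big[(G\times_KY)^H/W_H\big]\simeq\coprod_{H'}\big[Y^{H'}/(N_K(H')/H')\big],$$
where $H'$ runs through the finitely many $K$-conjugacy classes of subgroups of $K$ which are $G$-conjugate to $H$. The resulting formula for $\varphi^H\ind_K^G$ is linear over $\cN^G$, so it persists in $\cD$. In particular, naturally in $n$,
\begin{equation}\label{eq:mackey}
\varphi^HP_n^K\simeq\bigoplus_{H'}q_\sharp S^{-U_n^{H'}},\qquad q:B(N_K(H')/H')\lra BW_H .
\end{equation}

\begin{lemma}\label{lem:pure}
The object $hP_n^K$ lies in degree zero.
\end{lemma}

\begin{proof}
By \eqref{eq:mackey} and base change, $h_HP_n^K$ is a finite sum of objects $p_\sharp X$, where $X\in\Gr[BC]$ for some reductive $C$ and $e^*X$ is a twist of $\Q$. Apply Lemma \ref{lem:orbits}(i).
\end{proof}

Call a map in $\cD$ a \emph{ghost} if it is killed by $h$.

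\begin{lemma}\label{lem:ghost}
Every composite of $b$ ghosts is zero.
\end{lemma}

\begin{proof}
Let $\varphi^H_*$ be the right adjoint of $\varphi^H$. Suppose that $\Phi^KY=0$ whenever $\dim K<d$, and consider the unit
$$Y\lra Q=\prod_{(H),\ \dim H=d}\varphi_*^H\varphi^HY.$$
We claim that it is an equivalence on $\Phi^K$ for $\dim K\le d$. By Proposition \ref{prop:fixed}(ii),
$$\Phi^KQ\simeq\colim_n\prod_H\iHom(\varphi^HP_n^K,\varphi^HY).$$
By \eqref{eq:mackey} this vanishes if $\dim K<d$. If $\dim K=d$, the only contributions come from the finitely many subgroups $H'$ of finite index in $K$. For $H'\ne K$, the group $N_K(H')/H'$ is finite and $\dim U_n^{H'}$ eventually increases strictly. The transition maps then vanish on fibres, and so vanish. The term $H'=K$ contributes $\Phi^KY$, and the map to it is the equivalence of Proposition \ref{prop:fixed}(ii). This proves the claim.

Replace $Y$ by the fibre of $Y\to Q$ and continue. By Proposition \ref{prop:fixed}(i), every object is an iterated extension of $\dim G+1$ objects of the form $Q$. By adjunction and Lemma \ref{lem:orbits}(ii), a map into such a $Q$ vanishes after precomposition with $\rk G+1$ ghosts. The lemma follows.
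\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:abelian}]
The objects $X$ with $hX$ connective form a presentable subcategory, closed under colimits and extensions. They are the connective objects of an accessible t-structure \cite[1.4.4.11]{HA}. If $X$ is coconnective then so is $\iHom(P_n^K,X)$, by Lemma \ref{lem:pure}. Hence so is $\Phi^KX$, by Proposition \ref{prop:fixed}(ii), and so is $h_KX$, by Lemma \ref{lem:orbits}(i). Thus $h$ is t-exact.

The functor $h$ is also conservative and preserves colimits. It follows that the t-structure is separated, right complete and compatible with filtered colimits, and that its heart is the Grothendieck category $\cA(G)$.

For a family $V=(V_H)$ we have
$$\Phi^KIV\simeq\colim_n\prod_H\iHom(h_HP_n^K,V_H).$$
By Lemmas \ref{lem:pure} and \ref{lem:orbits}(i), $I$ is t-exact too. Beck's theorem now gives the description by coalgebras.

If $V$ lies in degree zero and $X\in\cA(G)$, then $[X,IV[s]]=[hX,V[s]]=0$ for $s>0$. So $IV$ is injective and has no higher $\Ext$ groups in $\cD$. Every $X\in\cA(G)$ embeds in $IhX$. By the dual of \cite[1.3.3.7]{HA}, $\cD$ and $D(\cA(G))$ have the same homologically bounded above objects. A class in $\Ext^b$ is a composite of $b$ classes in $\Ext^1$, and these are ghosts. So $\Ext^b=0$ by Lemma \ref{lem:ghost}.

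It remains to show that both categories are left complete. Since both are separated, the Milnor sequence reduces this to showing that a product of connective objects is $(-b)$-connective. In $D(\cA(G))$ this follows from the bound on injective dimension. For a connective $X\in\cD$, put $X_0=X$ and let $X_{s+1}$ be the fibre of $X_s\to IhX_s$. The maps $X_{s+1}\to X_s$ are ghosts, so $X$ is a retract of an iterated extension of the objects $IhX_s$ with $s<b$. Here $hX_s$ is $(-s)$-connective. As $I$ is t-exact and preserves products, the required bound follows.
\end{proof}

\section{Two applications}\label{sec:apps}
We first compute maps. Write $X\boxtimes m$ for the motivic $G$-spectrum corresponding to $X\in D(\cA(G))$ and $m\in\DM$.

\begin{cor}\label{cor:kunneth}
If $X$ and $m$ are compact, then for all $Y$ and $m'$,
$$[X\boxtimes m,\,Y\boxtimes m']\cong\bigoplus_{s,n}\Ext^s_{\cA(G)}(X,Y\tw n)\otimes\big[m,\,m'(-n)[-2n-s]\big].$$
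In particular, the bigraded ring of rational $G$-equivariant motivic stable stems is
$$\Ext^{**}_{\cA(G)}(\one,\one)\otimes H^{**}(k;\Q).$$
\end{cor}

\begin{proof}
The functor $X\otimes-:\Gr\to\cD$ has the colimit-preserving right adjoint $\iHom(X,-)$. Extending scalars to $\DM$, we see that the left-hand side is $[m,\iota\iHom(X,Y)\otimes m']$. Every object of $\Gr$ is the sum of its shifted homology groups, and the formula follows.
\end{proof}

Finally we return to topology. Take $k=\C$, and let $G_c$ be a maximal compact subgroup of $G(\C)$. Every compact Lie group arises in this way. Betti realization $\DM\to D(\Q)$ makes $\tw1$ act on $D(\Q)$ as $[2]$.

\begin{cor}\label{cor:betti}
The category of rational genuine $G_c$-spectra is equivalent, as a tensor category, to $D(\cA(G))\otimes_\Gr D(\Q)$.
\end{cor}

\begin{proof}
A closed subgroup $H_c\subseteq G_c$ has reductive Zariski closure $H$, and every reductive subgroup is conjugate to one of these. For a smooth $G$-variety $X$ we have $X(\C)^{H_c}=X^H(\C)$. Taking complex points therefore defines a tensor functor from $\cN^G\otimes_\cT D(\Q)$ to the $D(\Q)$-valued presheaves on the orbit category of $G_c$, and it commutes with fixed points.

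By Mostow's decomposition \cite{Mostow}, the inclusion $G_c/H_c\to(G/H)(\C)$ is an equivariant homotopy equivalence. So the functor is an equivalence by Lemma \ref{lem:cell}. Inverting the representation spheres in the target gives rational $G_c$-spectra \cite[Appendix C]{GM}, and it suffices to invert the complex ones. In the source it gives $\SH^G(\C)_\Q\otimes_\DM D(\Q)$. Now apply Theorem \ref{thm:main}.
\end{proof}

\appendix
\section{Cellularization}\label{app:cell}
Several equivalences above come from a variant of the Cellularization Principle of Greenlees and Shipley \cite{GScell}. For a set $\cK$ of objects in a presentable stable category $\cU$, write $\cK$-cell-$\cU$ for the localizing subcategory that it generates.

\begin{lemma}\label{lem:cell}
Let $F:\cU\to\cV$ be a colimit-preserving functor of presentable stable categories. Suppose that $F\cK$ generates $\cV$, and that $\map(x,X)\to\map(Fx,FX)$ is an equivalence for all $x\in\cK$ and $X\in\cU$. Then $F$ induces equivalences
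$$\cK\text{\rm -cell-}\cU\;\simeq\;\cU/\ker F\;\simeq\;\cV .$$
\end{lemma}

\begin{proof}
The hypothesis on mapping spectra extends to all $x$ in $\cK$-cell-$\cU$. So $F$ is fully faithful there, and its image is a localizing subcategory containing generators. The hypotheses also show that $\ker F$ is the right orthogonal of $\cK$. The quotient by that orthogonal is $\cK$-cell-$\cU$.
\end{proof}

\end{document}
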